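\documentclass[12pt]{amsart}
\usepackage{amssymb}
\makeatletter
\renewcommand{\thesubsection}{\thesection(\@roman\c@subsection)}
\makeatother
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\s}{\mathfrak s}
\newcommand{\algsl}{\mathfrak{sl}}
\newcommand{\D}{\mathsf D}
\newcommand{\Y}{\mathsf Y}
\newcommand{\U}{\mathsf U}
\newcommand{\A}{\mathcal A}
\newcommand{\I}{\mathcal I}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\ee}{\mathsf e}
\newcommand{\ff}{\mathsf f}
\newcommand{\hh}{\mathsf h}
\newcommand{\sa}{\mathsf a}
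\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Coproduct and elliptic monodromy]{Coproduct and elliptic monodromy for deformed double current algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a simple Lie algebra of rank at least two, we construct a coproduct on its deformed double current algebra and identify the completion of this algebra with a completion of the affine Yangian. We then prove, with the deformation parameter formal, the conjecture of Toledano Laredo and Yang that the monodromy of the elliptic Casimir connection is given by the quantum Weyl group of the quantum toroidal algebra.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

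A complex simple Lie algebra $\g$ gives rise to three quantum groups of double affine type: the quantum toroidal algebra, the affine Yangian and the deformed double current algebra $\D$. They are the counterparts of the double affine Hecke algebra and of its trigonometric and rational degenerations. The algebra $\D$, introduced in \cite{Gu1,Gu2,GY}, deforms the enveloping algebra of the universal central extension of $\g[u,v]$. Outside type $A$ it is the least understood of the three. Guay, Nakajima and Wendlandt \cite{GNW} constructed a coproduct on the affine Yangian and asked for analogues on the other two algebras. For quantum toroidal algebras, one is now provided by the work of Negu\c t \cite{Ne}. For $\D$, a coproduct with a parameter was known in type $A$ \cite{GRZ}, where it reflects the restriction functors of \cite{BE} for rational Cherednik algebras.

Quantum groups are also linked to one another by monodromy. The monodromy of the rational Casimir connection is given by Lusztig's quantum Weyl group \cite{TL1,ATL}. Toledano Laredo \cite{TL2} defined a trigonometric Casimir connection with values in the Yangian of $\g$ and conjectured a similar description in terms of the quantum loop algebra. This was proved for $\algsl_2$ in \cite{GTL3}, and a proof for general $\g$ has been announced (see \cite{EV}, and also \cite{Zh}). The third member of the family is the elliptic Casimir connection of Toledano Laredo and Yang \cite{TLY}, which takes values in a completion $\widehat\D$ of $\D$. They conjectured that its monodromy is described by the quantum Weyl group operators of the quantum toroidal algebra. We know of no proof in any type. Part of the problem is to make the toroidal algebra act on $\widehat\D$-modules in the first place.

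The main goal of this paper is to prove this conjecture (Theorem~\ref{thm:main}). For every elliptic curve, we construct a homomorphism with dense image from the quantum toroidal algebra to $\widehat\D$. It carries Lusztig's operators to the monodromy operators, up to one explicit central factor. Before that, we establish two structural results. Theorem~\ref{thm:cop} gives a coproduct on $\D$, which answers the question of \cite{GNW}. Theorem~\ref{thm:iso} identifies $\widehat\D$ with a completion of the affine Yangian at level zero, in analogy with Cherednik's isomorphisms for double affine Hecke algebras \cite{Ch}. Under this identification the coproduct of \cite{GNW} becomes a series expansion of ours (Proposition~\ref{prop:compare}).

The proof of Theorem~\ref{thm:main} has three steps. First, Theorem~\ref{thm:iso} turns the elliptic connection into a trigonometric Casimir connection for the affine root system. Its proof rests on the minimalistic presentation of \cite{GNW}, and it extends the trigonometric degeneration found in \cite{TLY}. Second, we let the elliptic curve vary. As in \cite{CEE,TLY}, the connection is constant in this direction only up to derivations. We produce these from Liouville's theorem; they play the role of the imaginary root corrections in \cite{AGW}. Third, we reduce to rank one at the cusp, as Cherednik did for the affine KZ equation. Here the equivalence of representations in \cite{GTL3} is not enough, because we need an equality of operators compatible with the functor of \cite{GTL2}. We obtain it in \S\ref{sec:rankone} by a scattering argument, which uses the compatibility of the Casimir and $q$KZ equations \cite{TV,TL2}.

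The coproduct makes sense for every value of $\hbar$. Theorems~\ref{thm:iso} and \ref{thm:main} concern completions, so $\hbar$ is formal in them. We do not treat $\algsl_2$ or the second parameter available in type $A$. No PBW theorem for $\D$ or for the affine Yangian is used.

\section{The deformed double current algebra}

Let $\g$ be simple of rank $\ell\ge2$, with Cartan subalgebra $\h$, roots $\Sigma\supset\Sigma_+$, highest root $\theta$, coroot lattice $\Lambda$ and dual Coxeter number $h^\vee$. The invariant form is normalized by $(\theta,\theta)=2$ and identifies $\h$ with $\h^*$. Root vectors satisfy $(x_\alpha,x_{-\alpha})=1$, and $\Omega=\sum_aX_a\otimes X^a$ is the Casimir tensor. We write $\ii=\sqrt{-1}$ and
\[
\{a,b\}=ab+ba,\qquad m(a\otimes b)=\tfrac12\{a,b\},\qquad \square(a)=a\otimes1+1\otimes a .
\]
Algebras, and tensor products of algebras and of their modules, are taken over $\C[\hbar]$.

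\begin{Definition}
The algebra $\D$ is generated by $U(\g[u])$ and $U(\g[v])$, with the two copies of $\g$ identified, by a central element $Z$, and by elements $P(X)$ depending linearly on $X\in\g$. With $Q(X)=Xu$ and $K(X)=Xv$, the remaining relation is
\begin{equation}\label{eq:def}
[K(X),Q(Y)]=P([X,Y])+(X,Y)Z+\frac\hbar4\sum_a\{[X,X_a],[X^a,Y]\}.
\end{equation}
\end{Definition}

For $\ell\ge3$ this is the algebra $\mathfrak D(\g)$ of \cite{GY}. There \eqref{eq:def} is imposed on root vectors for non-opposite roots, and the other cases are shown to hold with a central element $Z$. For $\ell=2$ we adopt the same relations.

The algebra $\D$ is bigraded by $\deg K=(1,0)$, $\deg Q=(0,1)$ and $\deg\hbar=\deg Z=(1,1)$. Let $\widehat\D$ be its completion for the total degree. A finite-dimensional $\D$-module is called \emph{nilpotent} if all elements of large degree kill it.

In $\g[u]\otimes\g[u]$ we denote the two copies of the variable by $u_1,u_2$. For a power series $f(w)$, set
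\[
\Omega_\alpha[f]=(x_\alpha\otimes x_{-\alpha})f(u_1-u_2),\qquad \kappa_\alpha[f]=m(\Omega_\alpha[f]),\qquad\kappa_\alpha=\kappa_\alpha[1].
\]
Then $\kappa_{-\alpha}[f(w)]=\kappa_\alpha[f(-w)]$ and $[Q(h),\kappa_\alpha[f]]=\alpha(h)\kappa_\alpha[wf]$ for $h\in\h$.

\subsection{A minimalistic presentation of $\D$}

\begin{Lemma}\label{lem:min}
The algebra $\D$ is generated by $U(\g[u])$, a central element $Z$ and the image of a $\g$-equivariant linear map $K\colon\g\to\D$, subject to the following relations for $h,h'\in\h$:
\begin{gather}
[K(h),Q(h')]=(h,h')Z+\hbar\sum_{\alpha\in\Sigma_+}\alpha(h)\alpha(h')\kappa_\alpha,\label{eq:KQ}\\
[K(h),K(h')]=0.\label{eq:KK}
\end{gather}
\end{Lemma}

\begin{proof}
The kernel of the bracket $\g\otimes\g\to\g$ is spanned by the tensors $X\otimes Y$ with $[X,Y]=0$ \cite{Ko}, and the conjugates of $\h\times\h$ are dense among commuting pairs \cite{Ri}. So $\h\otimes\h$ generates this kernel as a $\g$-module. All terms of \eqref{eq:def} other than $P$ are equivariant, hence \eqref{eq:KQ} is equivalent to the existence of $P$. Likewise, \eqref{eq:KK} says that $[K(X),K(Y)]$ factors through $[X,Y]$. For $\g\ne\algsl_2$ this is the defining relation of $\g[v]$, that is, the case $\hbar=0$ of Drinfeld's first presentation of the Yangian \cite[\S12.1]{CP}.
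\end{proof}

Let $\D'$ be the bigraded algebra obtained by omitting \eqref{eq:KK}, and $\widehat\D'$ its completion. For $\mu,h\in\h$, relation \eqref{eq:KQ} exponentiates in $\widehat\D'$ to
\begin{equation}\label{eq:exp}
e^{\ad Q(\mu)}K(h)=K(h)-(h,\mu)Z-\hbar\sum_{\alpha\in\Sigma_+}\alpha(h)\,\kappa_\alpha\Bigl[\frac{e^{\alpha(\mu)w}-1}{w}\Bigr].
\end{equation}

\begin{Lemma}\label{lem:dunkl}
If $\eta\in\Sigma$, $\eta(h)=0$ and $f\in\C[u]$, then
\[
[K(h),x_\eta f(u)]=\frac\hbar2\sum_{\substack{\alpha,\beta\in\Sigma\\ \alpha+\beta=\eta}}\alpha(h)\,
m\Bigl(x_\alpha\otimes[x_{-\alpha},x_\eta]\,\frac{f(u_1)-f(u_2)}{u_1-u_2}\Bigr).
\]
\end{Lemma}

\begin{proof}
Put $B_\alpha=\alpha(h)\,x_\alpha\otimes[x_{-\alpha},x_\eta]$. Since $\Omega$ is invariant and $\beta(h)=-\alpha(h)$, the flip exchanges $B_\alpha$ and $B_\beta$. Both sides vanish for $f=1$. Choose $\mu$ with $\eta(\mu)=1$, so that $x_\eta u^{n+1}=[Q(\mu),x_\eta u^n]$. By \eqref{eq:KQ},
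\[
[[K(h),Q(\mu)],x_\eta u^n]=\hbar\sum\alpha(\mu)\,m(B_\alpha u_2^n)=\frac\hbar2\sum m\bigl(B_\alpha(\alpha(\mu)u_2^n+\beta(\mu)u_1^n)\bigr).
\]
By induction,
\[
[Q(\mu),[K(h),x_\eta u^n]]=\frac\hbar2\sum m\Bigl(B_\alpha\bigl(\alpha(\mu)u_1+\beta(\mu)u_2\bigr)\frac{u_1^n-u_2^n}{u_1-u_2}\Bigr).
\]
As $\alpha(\mu)+\beta(\mu)=1$, the sum of these is the formula for $f=u^{n+1}$.
\end{proof}

\section{The coproduct}

Expanding in powers of $z^{-1}$, we set $\Delta_z(Z)=\square(Z)$ and
\begin{equation}\label{eq:cop}
\begin{aligned}
\Delta_z(Xf(u))&=Xf(u+z)\otimes1+1\otimes Xf(u),\\
\Delta_z(K(X))&=\square(K(X))-\hbar\,\frac{[X\otimes1,\Omega]}{z+u_1-u_2}.
\end{aligned}
\end{equation}

\begin{Theorem}\label{thm:cop}
These formulas define an algebra homomorphism $\Delta_z\colon\D\to(\D\otimes\D)(\!(z^{-1})\!)$.
\end{Theorem}

\begin{proof}
We use Lemma~\ref{lem:min}. Equivariance of $\Delta_z\circ K$ follows from the invariance of $\Omega$. Put $r_\alpha=\Omega_\alpha[(z+w)^{-1}]$, so that $\Delta_zK(h)=\square K(h)-\hbar\sum_{\alpha\in\Sigma}\alpha(h)r_\alpha$. We have
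\[
[\Delta_zQ(h'),r_\alpha]=\alpha(h')\Omega_\alpha[1],\qquad \Delta_z\kappa_\alpha=\square\kappa_\alpha+\Omega_\alpha[1]+\Omega_{-\alpha}[1],
\]
so \eqref{eq:KQ} is preserved.

For \eqref{eq:KK}, let $h_\eta=\eta(h')h-\eta(h)h'$ and $c_{\alpha\beta}=\alpha(h)\beta(h')-\alpha(h')\beta(h)$. Then
\begin{equation}\label{eq:comm}
[\Delta_zK(h),\Delta_zK(h')]=-\hbar\sum_\eta[\square K(h_\eta),r_\eta]+\frac{\hbar^2}2\sum_{\alpha,\beta}c_{\alpha\beta}[r_\alpha,r_\beta].
\end{equation}
Since $\eta(h_\eta)=0$, Lemma~\ref{lem:dunkl} applies. For $\alpha+\beta=\eta$ we have $\alpha(h_\eta)=c_{\alpha\beta}$ and $[x_{-\alpha},x_\eta]\otimes x_{-\eta}=-x_\beta\otimes[x_{-\alpha},x_{-\beta}]$. The divided difference of $(z+u-u_3)^{-1}$ is $-(z+u_1-u_3)^{-1}(z+u_2-u_3)^{-1}$. Hence
\begin{equation}\label{eq:half}
\sum_\eta[K(h_\eta)\otimes1,r_\eta]=\frac\hbar2\sum_{\alpha,\beta}c_{\alpha\beta}\,(m\otimes1)\,\frac{x_\alpha\otimes x_\beta\otimes[x_{-\alpha},x_{-\beta}]}{(z+u_1-u_3)(z+u_2-u_3)} ,
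\end{equation}
where we used that $c_{\alpha,-\alpha}=0$. Now split $[r_\alpha,r_\beta]$ by means of
\[
[a\otimes b,a'\otimes b']=\tfrac12\{a,a'\}\otimes[b,b']+[a,a']\otimes\tfrac12\{b,b'\}.
\]
In \eqref{eq:comm}, the first half cancels the contribution of \eqref{eq:half}. Exchanging the two factors and replacing $z$ by $-z$ sends $r_\alpha$ to $-r_{-\alpha}$. By this symmetry the second half cancels the contribution of $1\otimes K(h_\eta)$.
\end{proof}

A $\D$-module is \emph{supported} on a finite set $S\subset\C$ if each vector is killed by $\g\otimes g(u)\C[u]$ for some nonzero polynomial $g$ with roots in $S$. For example, a module is supported at $0$ if it has a grading that is bounded above, with $Q$ of degree $1$. The substitution $u\mapsto u+z$ extends to an automorphism of $\D$ fixing $K$ and $Z$. The pullback $V(z)$ of $V$ is then supported on $S+z$.

\begin{Corollary}\label{cor:tensor}
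If $V_1$ and $V_2$ have disjoint supports, then \eqref{eq:cop} at $z=0$ makes $V_1\otimes V_2$ a $\D$-module supported on their union. This tensor product is associative and commutative, via the usual maps.
\end{Corollary}

\begin{proof}
On a given vector, $(z+u_1-u_2)^{-1}$ acts through a quotient $\C[u_1]/(g_1)\otimes\C[u_2]/(g_2)$. So \eqref{eq:cop} is the expansion of a rational function that is regular at $z=0$, and the relations specialize. On a multiple product, for any order and bracketing, $K(X)$ acts by $\sum_aK(X)^{(a)}-\hbar\sum_{a<b}[X^{(a)},\Omega^{(ab)}]/(u_a-u_b)$. Each term of the second sum is symmetric in $a$ and $b$.
\end{proof}

\section{The affine Yangian and completions}

\subsection{A presentation of the affine Yangian}

Let $\hat\h=\h\oplus\C c\oplus\C d$ be the Cartan subalgebra of the untwisted affine algebra of $\g$, and let $\hat\h'=\h\oplus\C c$. The positive affine roots form the set $\hat\Sigma_+$. The simple ones are $\alpha_0=\delta-\theta,\alpha_1,\dots,\alpha_\ell$, and $d_j=(\alpha_j,\alpha_j)/2$. The Chevalley generators $x_j^\pm$ satisfy $[x_j^+,x_j^-]=h_j=d_j\alpha_j^\vee$, with $x_0^\pm=x_{\mp\theta}t^{\pm1}$. They span a copy $\s_j$ of $\algsl_2$.

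Let $\Y$ be the Yangian of the derived affine algebra \cite[Definition 2.1]{GNW}, taken over $\C[\hbar]$, modulo $c$. It has generators $x_{jr}^\pm,h_{jr}$ of degree $r\ge0$, with $\deg\hbar=1$, and it receives a map from $U(\g[t^{\pm1}])$. Define a linear map $T\colon\hat\h'\to\Y$ by $T(h_j)=h_{j1}-\frac\hbar2h_j^2$. For $\beta\in\hat\Sigma_+$, let $C_\beta$ be the canonical tensor of the root spaces of $\beta$ and $-\beta$, and put $\kappa_\beta=m(C_\beta)$.

A linear map $f$ from $\hat\h'$ to an algebra receiving $\g[t^{\pm1}]$ will be called \emph{$j$-adjoint} if the following hold: its values commute with $\h$; $f(\Ker{\alpha_j})$ commutes with $\s_j$; and $f(h_j)$ is the value at $h_j$ of an $\s_j$-equivariant linear map defined on $\s_j$. Here $\Ker{\alpha_j}$ is the kernel of $\alpha_j$.

If $S\subset\hat\Sigma_+\setminus\{\alpha_j\}$ is an $\alpha_j$-string, then $C=\sum_{\beta\in S}C_\beta$ is $\s_j$-invariant, so $X\mapsto m([X\otimes1,C])$ is equivariant. Therefore
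\begin{equation}\label{eq:string}
\sum_{\beta\in S}\kappa_\beta\ \text{ commutes with }\s_j,\quad\text{and}\quad h\mapsto\sum_{\beta\in S}\beta(h)\kappa_\beta\ \text{ is $j$-adjoint.}
\end{equation}

\begin{Proposition}\label{prop:pres}
The algebra $\Y$ is generated by $U(\g[t^{\pm1}])$ and the image of $T$, subject to:
\begin{enumerate}
\item[(E)] for each $j$, the map $h\mapsto T(h)+\frac\hbar2\alpha_j(h)\kappa_{\alpha_j}$ is $j$-adjoint;
\item[(C)] $[T(h),T(h')]=0$ for all $h,h'\in\hat\h'$.
\end{enumerate}
\end{Proposition}

\begin{proof}
By \cite[Theorem 2.13]{GNW}, it suffices to impose the relations of the loop algebra, the weights of $x_{j1}^\pm$ and $h_{j1}$, relation (C), and
\begin{gather}
[T(h),x_j^\pm]=\pm\alpha_j(h)x_{j1}^\pm,\qquad [x_{i1}^+,x_j^-]=\delta_{ij}h_{i1}=[x_i^+,x_{j1}^-],\label{eq:g1}\\
[x_{i1}^\pm,x_j^\pm]-[x_i^\pm,x_{j1}^\pm]=\pm\tfrac\hbar2(\alpha_i,\alpha_j)\{x_i^\pm,x_j^\pm\}.\label{eq:g2}
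\end{gather}
(That theorem is stated for $\hbar=1$. Its proof uses homogeneous identities and never divides by $\hbar$, so it holds over $\C[\hbar]$.)

The first relation in \eqref{eq:g1}, together with the case $i=j$ of the others, is equivalent to (E). The equivariant map in question sends $x_j^\pm$ to $x_{j1}^\pm-\frac\hbar4\{h_j,x_j^\pm\}$.

Assume (E) and let $i\ne j$. Choose $h$ with $\alpha_i(h)=1$ and $\alpha_j(h)=0$. Then $x_{i1}^\pm=\pm[T(h),x_i^\pm]$ commutes with $x_j^\mp$, which completes \eqref{eq:g1}. Let $R$ be the difference of the two sides of \eqref{eq:g2} for the sign $+$. By \eqref{eq:g1}, $R$ commutes with $x_i^-$ and $x_j^-$. Since $\ell\ge2$, one of the Cartan integers $a_{ij},a_{ji}$ is at least $-1$. So $R$ has positive weight for $\s_i$ or $\s_j$. These act locally finitely by (E), hence $R=0$. The sign $-$ is treated in the same way.
\end{proof}

\subsection{Statement of the isomorphism}

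Note that $T(c)$ is central. Let $\I\subset\Y$ be the ideal generated by $\hbar$, $T(\hat\h')$ and $\g\otimes(t-1)$, and let $\widehat\Y$ be the $\I$-adic completion. The ideal $\I^n$ contains all elements of degree $n$. In $\widehat\Y$ we put $u=-\log t$ and $Q(X)=Xu$, so that $\kappa_\alpha[f]$ is defined there too. Set
\[
b(w)=\frac1{1-e^{-w}}-\frac1w,\qquad b_0(w)=b(w)-\frac12 .
\]
The function $b_0$ is odd.

\begin{Theorem}\label{thm:iso}
There is an isomorphism $\Phi\colon\widehat\Y\to\widehat\D$ such that, for $h\in\h$,
\begin{equation}\label{eq:Phi}
Xt^n\mapsto Xe^{-nu},\qquad T(c)\mapsto Z,\qquad T(h)\mapsto K(h)-\hbar\sum_{\alpha\in\Sigma_+}\alpha(h)\kappa_\alpha[b].
\end{equation}
\end{Theorem}

\subsection{Proof of Theorem~\ref{thm:iso}, Part I}

Define $t$ and $T$ in $\widehat\D'$ by \eqref{eq:Phi}. We check (E). The map
\begin{equation}\label{eq:J}
J(X)=K(X)-\frac\hbar2\,m\bigl([X\otimes1,\Omega]\,b_0(u_1-u_2)\bigr)
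\end{equation}
is $\g$-equivariant, and $J(h)=T(h)+\frac\hbar2\sum_{\alpha\in\Sigma_+}\alpha(h)\kappa_\alpha$. With \eqref{eq:string}, this gives (E) for $j\ne0$.

For $j=0$, apply the automorphism $e^{-\ad Q(\theta^\vee)/2}$, which carries $\s_0$ to the subalgebra $\s_\theta\subset\g$ of the root $\theta$. By \eqref{eq:exp}, for $h\in\h$ it sends $T(h)+\frac\hbar2\alpha_0(h)\kappa_{\alpha_0}$ to
\[
K(h)+\tfrac12(h,\theta^\vee)Z-\hbar\sum_{\alpha\in\Sigma_+}\alpha(h)\kappa_\alpha[f_\alpha].
\]
Here $f_\alpha$ equals $b$, $\frac1{2\sinh(w/2)}-\frac1w$ or $b_0$ according as $\alpha(\theta^\vee)$ is $0$, $1$ or $2$.

The roots of the first kind contribute elements that commute with $\s_\theta$ and vanish for $h=\theta^\vee$. In the other two cases $f_\alpha$ is odd. So their contribution to the sum is $\frac12m([h\otimes1,C]f_\alpha(u_1-u_2))$, where $C$ is $\s_\theta$-invariant, and this is equivariant in $h$. Finally, the multiples of $Z$ cancel on $\alpha_0^\vee=c-\theta^\vee$. This proves (E).

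\subsection{A family of commuting elements}\label{ss:A}

Let $\A$ be either $\Y/\I^N$ or the quotient of $\D'$ by the elements of degree $\ge N$. In both cases (E) holds. All our functions take values in finite-dimensional subspaces of $\A$. For $\lambda\in\hat\h$ with $\Re\delta(\lambda)>0$, and $h\in\hat\h'$, set
\begin{equation}\label{eq:A}
A_h(\lambda)=T(h)-\hbar\sum_{\beta\in\hat\Sigma_+}\frac{\beta(h)}{e^{\beta(\lambda)}-1}\,\kappa_\beta .
\end{equation}
The series converges because $\kappa_{\alpha+n\delta}$ is polynomial in $n$. We often write $\delta$ for $\delta(\lambda)$.

Let $n_j=\exp(e_j)\exp(-f_j)\exp(e_j)$, where $e_j,f_j=x_j^\pm/\sqrt{d_j}$. It acts on $\A$ by an automorphism $\tau_j$. By (E), $\tau_jT(h)=T(s_jh)-\hbar\alpha_j(h)\kappa_{\alpha_j}$. Also $\tau_j\kappa_{\alpha_j}=\kappa_{\alpha_j}$, and $\tau_j\kappa_\beta=\kappa_{s_j\beta}$ for $\beta\ne\alpha_j$. Hence
\begin{equation}\label{eq:equiv}
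\tau_jA_h(\lambda)=A_{s_jh}(s_j\lambda).
\end{equation}
A product of the $n_j$ that lifts the translation by $\mu\in\Lambda$ equals $t^{-\mu}=e^{Q(\mu)}$ times an element of the torus. So, for $h\in\h$,
\begin{equation}\label{eq:transl}
e^{\ad Q(\mu)}A_h(\lambda)=A_h(\lambda+\delta\mu)-(h,\mu)T(c).
\end{equation}

At a generic point $\lambda$ of the divisor $e^{\alpha_j}=1$, the function $e^\beta$ is constant along $\alpha_j$-strings. Thus
\begin{equation}\label{eq:wall}
A_h(\lambda+\tfrac y2\alpha_j^\vee)=-\frac{\hbar\,\alpha_j(h)\kappa_{\alpha_j}}y+A_h^0+yA_h^1+\cdots,
\end{equation}
where $h\mapsto A_h^0$ is $j$-adjoint by (E) and \eqref{eq:string}.

\begin{Proposition}\label{prop:flat}
For $h,h'\in\h$ we have $[A_h(\lambda),A_{h'}(\lambda)]=[T(h),T(h')]$, and this element commutes with $Q(\h)$.
\end{Proposition}

\begin{proof}
Call the commutator $\mathsf R(\lambda)$. To compute its residue along $e^{\alpha_j}=1$, we may assume $\alpha_j(h)=0$. The residue is then a multiple of $[A_h^0,\kappa_{\alpha_j}]=0$. By \eqref{eq:equiv}, $\mathsf R$ has no poles at all.

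Fix $\delta$. As a function on $\h$, $\mathsf R$ has a Fourier expansion $\sum_\nu\mathsf R_\nu e^\nu$ over the root lattice. By \eqref{eq:transl}, $e^{\delta\nu(\mu)}\mathsf R_\nu=e^{\ad Q(\mu)}\mathsf R_\nu$ for $\mu\in\Lambda$. The operator $e^{\ad Q(\mu)}$ is unipotent. So $\mathsf R_\nu=0$ for $\nu\ne0$, and $\mathsf R_0$ commutes with $Q(\h)$.

To find $\mathsf R_0$, expand \eqref{eq:A} in the functions $e^{-k\beta}$ on the region where all $\Re\alpha_j>0$. Only real roots occur. A term $[\kappa_\beta,\kappa_{\beta'}]$ can contribute to $\mathsf R_0$ only if $\beta$ and $\beta'$ are proportional on $\h$. In that case its coefficient $\beta(h)\beta'(h')-\beta(h')\beta'(h)$ vanishes.
\end{proof}

Let $p=e^{-\delta}$ and define
\[
\vartheta(y)=2\sinh\frac y2\prod_{n\ge1}\frac{(1-p^ne^y)(1-p^ne^{-y})}{(1-p^n)^2},\qquad \varphi(y,w)=\frac{\vartheta(y+w)}{\vartheta(y)\vartheta(w)}.
\]
Then $\varphi(y+\delta,w)=e^w\varphi(y,w)$, and Kronecker's expansion reads
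\[
\varphi(y,w)=\frac1{1-e^{-w}}+\sum_{n\ge0}\frac{e^{-nw}}{e^{y+n\delta}-1}-\sum_{n\ge1}\frac{e^{nw}}{e^{-y+n\delta}-1}.
\]
Since $\kappa_\alpha[e^{\mp nw}]=\kappa_{\pm\alpha+n\delta}$, we obtain
\begin{equation}\label{eq:ell}
A_h(\lambda)=K(h)-\hbar\sum_{\alpha\in\Sigma_+}\alpha(h)\,\kappa_\alpha\Bigl[\varphi(\alpha(\lambda),w)-\frac1w\Bigr]\qquad(h\in\h).
\end{equation}
In $\widehat\Y$, the element $K(h)$ is defined here by solving \eqref{eq:Phi}.

\subsection{Proof of Theorem~\ref{thm:iso}, Part II}

We claim that in $\widehat\D'$
\begin{equation}\label{eq:TTKK}
[T(h),T(h')]=[K(h),K(h')].
\end{equation}
Let $\mathsf R$ be the left side, and regard \eqref{eq:ell} as a function of $\lambda\in\h$. By \eqref{eq:exp}, applying $e^{a\ad Q(\lambda)}$ to \eqref{eq:ell} replaces $\varphi$ by $e^{ayw}\varphi$, up to central terms. By Proposition~\ref{prop:flat}, this does not change the commutator.

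We may therefore replace $\vartheta$ by the Weierstrass $\sigma$-function of the lattice $L_\delta=2\pi\ii\Z+\delta\Z$. The component $\mathsf R^{(n)}$ of bidegree $(2,n)$ is then homogeneous of degree $-n$ in $(\lambda,L_\delta)$. It is also independent of $\lambda$ and $\delta$. Since $(2\pi\ii/\delta)L_\delta=L_{4\pi^2/\delta}$, we get $\mathsf R^{(n)}=(2\pi\ii/\delta)^{-n}\mathsf R^{(n)}$ for all $\delta$. So $\mathsf R=\mathsf R^{(0)}$, which is \eqref{eq:TTKK}. Hence (C) holds in $\widehat\D$, and \eqref{eq:Phi} defines a continuous homomorphism $\Phi$.

We now construct its inverse. In the Yangian of $\g$, the map $h\mapsto T(h)+\frac\hbar2\sum_{\alpha\in\Sigma_+}\alpha(h)\kappa_\alpha$ extends to Drinfeld's equivariant map $J$ \cite{Dr,GRW}. Thus \eqref{eq:J} defines an equivariant map $K\colon\g\to\widehat\Y$. Put $Z=T(c)$.

Substituting \eqref{eq:ell} into \eqref{eq:transl} gives \eqref{eq:exp} for $\mu\in\Lambda$. Modulo $\I^N$ both sides are polynomial in $\mu$, and the linear term is \eqref{eq:KQ}. We obtain a continuous homomorphism $\widehat\D'\to\widehat\Y$. By \eqref{eq:TTKK} and (C), it factors through $\widehat\D$. It is inverse to $\Phi$ on generators. \qed

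\subsection{Comparison of the coproducts}

The coproduct of \cite{GNW} is primitive on the loop algebra and satisfies
\begin{equation}\label{eq:GNW}
\Delta T(h)=\square T(h)-\hbar\sum_{\beta\in\hat\Sigma_+\ \mathrm{real}}\beta(h)\,x_{-\beta}\otimes x_\beta .
\end{equation}
Let $V_1,V_2$ be nilpotent modules and let $\Re z<0$. The module $V_1(z)\otimes V_2$ of Corollary~\ref{cor:tensor} is supported on $\{z,0\}$. Since $b$ is holomorphic at $0$ and $\pm z$, formula \eqref{eq:Phi} makes sense on it.

\begin{Proposition}\label{prop:compare}
On $V_1(z)\otimes V_2$, the series \eqref{eq:GNW} converges to the operator $T(h)$ given by \eqref{eq:Phi}.
\end{Proposition}

\begin{proof}
By \eqref{eq:cop}, this operator is
\[
\square T(h)-\hbar\sum_{\alpha\in\Sigma_+}\alpha(h)\Bigl(\Omega_\alpha\Bigl[\frac1{1-e^{-w-z}}\Bigr]+\Omega_{-\alpha}\Bigl[\frac1{1-e^{w+z}}\Bigr]\Bigr).
\]
Expand in powers of $e^{w+z}$, which is the action of $t_2/t_1$. The two terms give the roots $-\alpha+n\delta$ for $n\ge1$ and $\alpha+n\delta$ for $n\ge0$, respectively.
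\end{proof}

\section{The elliptic Casimir connection}

\subsection{Monodromy operators}

Fix $\delta\in\C$ with $\Re\delta>0$, and view the affine roots as affine functions on $\h$. Let $\h_{\mathrm{reg}}$ be the set where no root in $\Sigma$ takes a value in $L_\delta$. The \emph{elliptic Casimir connection} on $\h_{\mathrm{reg}}$ is
\[
\nabla=\dd-K(\dd\lambda)+\sum_{\alpha\in\Sigma_+}\Bigl(\hbar\,\kappa_\alpha\Bigl[\varphi(\alpha,w)-\frac1w\Bigr]+\frac Z{h^\vee}\frac{\vartheta'(\alpha)}{\vartheta(\alpha)}\Bigr)\dd\alpha .
\]
This is the connection of \cite{TLY}, written for the lattice $L_\delta$ and with the generators rescaled by means of the bigrading.

Consider the affine Weyl denominator $\mathcal W=e^{\hat\rho}\prod_{\beta\in\hat\Sigma_+}(1-e^{-\beta})^{\operatorname{mult}\beta}$. Here $\hat\rho(\alpha_j^\vee)=1$, so $\hat\rho(c)=h^\vee$. By \eqref{eq:ell},
\begin{equation}\label{eq:nabla}
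\nabla=\dd-A+\frac Z{h^\vee}\,\dd\log\mathcal W
\end{equation}
on the level set of $\delta$ in $\hat\h$; the right side is trivial in the direction $c$. So $\nabla$ is flat, invariant under $2\pi\ii\Lambda$, and equivariant for the pairs $(s_j,n_j)$, $0\le j\le\ell$. These generate an extension of $\mathsf W=W\ltimes(L_\delta\otimes\Lambda)$ by the signs $n_j^2$, where $W$ is the Weyl group of $\g$.

Let $\mathcal C$ be the convex set on which all $\Re\alpha_j>0$, and take $\lambda\in\mathcal C$. For $0\le j\le\ell$ and $k\in\Z$, let $\gamma_{j,k}$ be a path from $\lambda$ to its reflection in the hyperplane $\alpha_j=2\pi\ii k$. We require it to stay in $\mathcal C\cup s_j\mathcal C$, except for one crossing of their common wall, at a point with $2\pi(k-1)<\Im\alpha_j<2\pi k$. This determines its homotopy class. These paths generate the double affine braid group $\pi_1(\h_{\mathrm{reg}}/\mathsf W)$ \cite{vdL}. On a nilpotent module, the corresponding monodromy operators are
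\[
\mathsf m_{j,k}(\lambda)=n_j\circ(\text{parallel transport of $\nabla$ along }\gamma_{j,k}).
\]

\subsection{Statement of the main theorem}

Let $\U$ be the quantum toroidal algebra of $\g$. By this we mean the quantum loop algebra of the affine Cartan matrix in Drinfeld's presentation \cite[\S2]{GTL2}, taken over $\C[\![\hbar]\!]$ with $q_j=e^{\pi\ii\hbar d_j}$. Denote its raising and lowering generators by $E_{j,k}$ and $F_{j,k}$.

The pair $(E,F)=(E_{j,-k},F_{j,k})$ satisfies the relations of $U_{q_j}(\algsl_2)$. Its quantum Weyl group operator \cite[\S5.2]{Lu} acts on vectors of weight $n$ by
\[
\T_{j,k}=\sum_{r_2-r_1-r_3=n}(-1)^{r_2}q_j^{\,r_2-r_1r_3}E^{(r_1)}F^{(r_2)}E^{(r_3)} .
\]

\begin{Theorem}\label{thm:main}
For every $\delta$ with $\Re\delta>0$ and every $\lambda\in\mathcal C$, there is an algebra homomorphism $\Xi_\lambda\colon\U\to\widehat\D$ with dense image such that, on every nilpotent $\D$-module,
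\[
\mathsf m_{j,k}(\lambda)=e^{\pi\ii Z/h^\vee}\,\Xi_\lambda(\T_{j,k})\qquad(0\le j\le\ell,\ k\in\Z).
\]
\end{Theorem}

The equality passes to inverse limits of nilpotent modules. These include the completion of $\D\otimes_{U(\g)}V$ for any finite-dimensional $\g$-module $V$.

\subsection{From the toroidal algebra to the affine Yangian}

Let $\xi_j(\zeta)=1+\hbar\sum_rh_{jr}\zeta^{-r-1}$ and
\[
g_j^\pm(\zeta)=\lim_{N\to\infty}N^{\mp\hbar h_j}\prod_{n=1}^N\xi_j(\zeta\pm n).
\]
In each degree, $g_j^\pm$ is holomorphic at $\zeta=0$. Using the upper signs for $E$ and the lower signs for $F$, set
\begin{equation}\label{eq:Ups}
\Upsilon(E_{j,k}),\,\Upsilon(F_{j,k})=q_j^{\pm1/2}\,\frac{\Gamma(1+\hbar d_j)}{\sqrt{d_j}}\Res_{\zeta=0}\,e^{2\pi\ii k\zeta}g_j^\pm(\zeta)\sum_{r\ge0}x_{jr}^\pm\zeta^{-r-1}.
\end{equation}
The Cartan currents are given by $g_j^+\xi_jg_j^-$. Apart from the harmless factors $q_j^{\pm1/2}$, these are the formulas of Gautam and Toledano Laredo \cite[\S5]{GTL2}, in which the residue is an integral around the poles. They prove that the formulas give an action of the quantum loop algebra on any finite-dimensional module over the Yangian of a semisimple Lie algebra. Their hypotheses are that $\hbar\notin\mathbb Q$ and that no two poles differ by a nonzero integer.

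\begin{Lemma}\label{lem:Ups}
These formulas define a homomorphism $\Upsilon\colon\U\to\widehat\Y$ with dense image.
\end{Lemma}

\begin{proof}
Each defining relation of $\U$ involves at most two vertices, and any two vertices span a diagram of finite type. So it suffices to check the relations in the completion, for the degree, of a Yangian of finite type.

Take a finite-dimensional module over such a Yangian and rescale the elements of degree $r$ by $\varepsilon^r$. For small $\varepsilon$, the operators of \cite{GTL2} are holomorphic in $\varepsilon$, and \eqref{eq:Ups} is their Taylor series. Hence each homogeneous component of each relation kills all finite-dimensional modules. These modules separate the elements of the Yangian \cite[Appendix]{GTL1}, so the relations hold.

Up to nonzero scalars, the lowest degree terms of $\Upsilon(E_{j,0})$ and $\Upsilon(E_{j,1}-E_{j,0})$ are $x_j^+$ and $x_{j1}^+$, and similarly for $F$. This proves density.
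\end{proof}

\section{The monodromy in rank one}\label{sec:rankone}

In this section we work in the Yangian of $\algsl_2$, completed for the degree. Let $\ee,\ff,\hh$ be the standard basis of $\algsl_2$. Put $\kappa=\frac12\{\ee,\ff\}$, $\sa=\frac12T(\hh)$ and $q=e^{\pi\ii\hbar}$. A tilde denotes the involution given by conjugation by $n=\exp(\ee)\exp(-\ff)\exp(\ee)$. By (E), $\tilde\sa=-\sa-\hbar\kappa$. Consider the equation
\begin{equation}\label{eq:ode}
\frac{\dd\Psi}{\dd y}=A(y)\Psi,\qquad A(y)=\sa-\frac{\hbar\kappa}{e^y-1}.
\end{equation}
It has a unique solution $\Psi_+=(1+O(e^{-y}))e^{\sa y}$ on $\Re y>0$. The function $\Psi_-(y)=\tilde\Psi_+(-y)$ is a solution on $\Re y<0$. For $\epsilon=\pm1$, continue both to the strip $0<\epsilon\Im y<2\pi$ and write $\Psi_+=\Psi_-M_\epsilon$. Then $\tilde M_-=M_+^{-1}$.

Let $E,F$ be given by \eqref{eq:Ups} with $k=0$, and let $\T$ be their quantum Weyl group operator.

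\begin{Theorem}\label{thm:rankone}
On a finite-dimensional module killed by all elements of large degree, $nM_-=\T$.
\end{Theorem}

\subsection{An auxiliary system}

We compute modulo elements of large degree. Then $\xi(\zeta)$ and $x^\pm(\zeta)=\hbar\sum_rx_r^\pm\zeta^{-r-1}$ are polynomials in $\zeta^{-1}$, and all functions below take values in a finite-dimensional algebra.

Let $\eta=\zeta-\varsigma$, where $\varsigma$ is the shift $x_r^\pm\mapsto x_{r+1}^\pm$. Then $\eta\,x^+(\zeta)=\hbar\ee$ and $\eta\,x^-(\zeta)=\hbar\ff$. By the defining relations, $\Ad\xi(\zeta)$ acts on $x_r^\pm$ by $\bigl(\frac{\eta+\hbar}{\eta-\hbar}\bigr)^{\pm1}$. Define series $k_1=1+\frac{\hbar\hh}{2\zeta}+\cdots$ and $k_2=1-\frac{\hbar\hh}{2\zeta}+\cdots$ by
\[
k_2(\zeta)k_2(\zeta-\hbar)\xi(\zeta)=1,\qquad k_1=\xi k_2 .
\]
Taking logarithms, we find that on $x_r^\pm$
\begin{equation}\label{eq:Adk}
\Ad k_1=\Bigl(\frac\eta{\eta-\hbar}\Bigr)^{\pm1},\qquad \Ad k_2=\Bigl(\frac\eta{\eta+\hbar}\Bigr)^{\pm1}.
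\end{equation}
Consider the matrices
\begin{gather*}
\mathsf L(\zeta)=\begin{pmatrix}1&x^-\\0&1\end{pmatrix}\begin{pmatrix}k_1&0\\0&k_2\end{pmatrix}\begin{pmatrix}1&0\\x^+&1\end{pmatrix},\qquad \mathsf C=\begin{pmatrix}\kappa&\ff\\\ee&\kappa\end{pmatrix},\\
\mathsf B(\zeta)=\begin{pmatrix}\zeta+\sa&0\\-\hbar\ee&\sa\end{pmatrix}-\frac{\hbar\mathsf C}{e^y-1},\qquad
\mathsf B'(\zeta)=\begin{pmatrix}\zeta+\sa&-\hbar\ff\\0&\sa\end{pmatrix}-\frac{\hbar\mathsf C}{e^y-1}.
\end{gather*}

\begin{Lemma}\label{lem:L}
The matrix $\mathsf L$ commutes with the diagonal action of $\algsl_2$, and $\mathsf L\mathsf B=\mathsf B'\mathsf L$.
\end{Lemma}

\begin{proof}
By \eqref{eq:Adk}, $[\ee,k_2]=k_2x^+$ and $[\ff,k_2]=-x^-k_2$. The defining relations give
\[
[\ee,x^+]=-(x^+)^2,\qquad[\ff,x^-]=(x^-)^2,\qquad[\ee,x^-]=\xi-1=[x^+,\ff].
\]
It follows that
\begin{gather*}
[\ee,\mathsf L_{22}]=\mathsf L_{21},\qquad[\ee,\mathsf L_{21}]=0,\qquad[\ee,\mathsf L_{12}]=\mathsf L_{11}-\mathsf L_{22},\\
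[\ff,\mathsf L_{22}]=-\mathsf L_{12},\qquad[\ff,\mathsf L_{12}]=0,\qquad[\ff,\mathsf L_{21}]=\mathsf L_{22}-\mathsf L_{11}.
\end{gather*}
The Jacobi identity then gives $[\ee,\mathsf L_{11}]=-\mathsf L_{21}$ and $[\ff,\mathsf L_{11}]=\mathsf L_{12}$. These relations are the first assertion.

In particular $\mathsf L$ commutes with $\mathsf C$, since $\mathsf C+\frac12$ is the diagonal action of $\kappa$. The two triangular factors of $\mathsf L$ conjugate the constant terms of $\mathsf B$ and $\mathsf B'$ to $\diag(\zeta+\sa,\sa)$, because $[\sa,x_r^\pm]=\pm x_{r+1}^\pm$. This diagonal matrix commutes with $\diag(k_1,k_2)$.
\end{proof}

Conjugating by $n\otimes n$ gives a second factorization:
\begin{equation}\label{eq:L2}
\mathsf L=\begin{pmatrix}1&0\\-\tilde x^-&1\end{pmatrix}\begin{pmatrix}\tilde k_2&0\\0&\tilde k_1\end{pmatrix}\begin{pmatrix}1&-\tilde x^+\\0&1\end{pmatrix}.
\end{equation}
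Let $D=\diag(e^{-y},1)$. Multiplication by $D$ takes solutions of $\dd\phi/\dd y=\mathsf B'(\zeta)\phi$ to solutions of $\dd\phi/\dd y=\mathsf B(\zeta-1)\phi$.

\subsection{Scattering coefficients}

For $\zeta\notin\Z$, the system $\dd\phi/\dd y=\mathsf B(\zeta)\phi$ has unique column solutions at $y=+\infty$ of the form
\[
\phi_1=\Bigl(\tbinom1{-x^+}+O(e^{-y})\Bigr)e^{(\zeta+\sa)y},\qquad\phi_2=\Bigl(\tbinom01+O(e^{-y})\Bigr)e^{\sa y}.
\]
The dual system $\dd\psi/\dd y=-\psi\mathsf B(\zeta)$ has unique row solutions at $y=-\infty$ of the form
\[
\psi_1=e^{(\tilde\sa-\zeta)y}\bigl((1,-\tilde x^+)+O(e^y)\bigr),\qquad\psi_2=e^{\tilde\sa y}\bigl((0,1)+O(e^y)\bigr).
\]
Here $O(e^{\mp y})$ stands for a power series in $e^{\mp y}$ without constant term. The $n$-th step of the recursion for its coefficients inverts an operator with eigenvalues $n$ and $n-\zeta$ for the index $1$. For the index $2$ the eigenvalues are $n$ and $n+\zeta$. So $\phi_1,\psi_1$ are holomorphic for $\Re\zeta<0$, and $\phi_2,\psi_2$ are holomorphic for $\Re\zeta>-1$.

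Fix $\epsilon$, and put $M=M_\epsilon$ and $y_0=\epsilon\pi\ii$. On the corresponding strip, the products $M_{ab}(\zeta)=\psi_a\phi_b$ do not depend on $y$. We need three of their properties.

The first is a difference equation. Comparing leading terms, using Lemma~\ref{lem:L} and \eqref{eq:L2}, we get $D\mathsf L(\zeta)\phi_b(\zeta)=\phi_b(\zeta-1)k_b(\zeta)$ and $\psi_a(\zeta-1)D\mathsf L(\zeta)=\tilde k_{3-a}(\zeta)\psi_a(\zeta)$. Hence
\begin{equation}\label{eq:shift}
M_{ab}(\zeta-1)\,k_b(\zeta)=\tilde k_{3-a}(\zeta)\,M_{ab}(\zeta).
\end{equation}

The second describes the poles. The fundamental solution $(1+O(e^{-y}))e^{y\mathsf B(+\infty)}$ is holomorphic at $\zeta=0$, and its first column is $\phi_1+\phi_2x^+$. Likewise, $\psi_1(\zeta-1)D$ and $\psi_2(\zeta-1)D$ solve the dual system for $\mathsf B'(\zeta)$, with leading coefficients $(1,0)$ and $(\tilde x^-,1)$ at $-\infty$. So $\psi_2(\zeta-1)-\tilde x^-(\zeta)\psi_1(\zeta-1)$ is holomorphic at $\zeta=0$. Therefore the two functions
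\begin{equation}\label{eq:poles}
M_{21}(\zeta)+M_{22}(\zeta)x^+(\zeta),\qquad M_{21}(\zeta-1)-\tilde x^-(\zeta)M_{11}(\zeta-1)
\end{equation}
are holomorphic at $\zeta=0$.

The third is the behaviour at infinity.

\begin{Lemma}\label{lem:asym}
As $|\Im\zeta|\to\infty$ with $\Re\zeta$ bounded, $M_{11}$ and $M_{22}$ tend to $M$, and $M_{21}=o(e^{\zeta y_0})$.
\end{Lemma}

\begin{proof}
It is enough to prove, at $y=y_0$, that $e^{-\zeta y}\phi_1\to\binom{\Psi_+}0$ and $\phi_2\to\binom0{\Psi_+}$, together with the analogous limits for the rows, which involve $\Psi_-^{-1}$. We treat the columns; the rows are handled in the same way.

The operators inverted in the recursion are diagonal, with entries $n$ and $n\pm\zeta$, up to terms of positive degree. Their inverses are therefore uniformly bounded for $|\Im\zeta|\ge1$, and $(n\pm\zeta)^{-1}\to0$. So for a large real $R$ the series converge uniformly at $y_0+R$, and the limits hold at that point.

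On the segment from $y_0+R$ to $y_0$, make the gauge transformation $\diag(e^{\zeta(y-y_0)},1)$. It is bounded, and so is its inverse. The new system has diagonal entries $A(y)$, and its off-diagonal entries carry the factors $e^{\mp\zeta(y-y_0)}$. By the Riemann--Lebesgue lemma, its transport tends to that of its diagonal part.
\end{proof}

\begin{Proposition}\label{prop:inter}
Let $E^\circ=q^{-1/2}E$ and $F^\circ=q^{1/2}F$. Then
\[
\tilde F^\circ M_\epsilon=-q^{-\epsilon\hh/2}\,M_\epsilon\,E^\circ\,q^{-\epsilon\hh/2}.
\]
\end{Proposition}

\begin{proof}
Let $\hh_1=\hh/2$, $\hh_2=-\hh/2$ and
\[
G_a^\pm(\zeta)=\lim_{N\to\infty}N^{\mp\hbar\hh_a}\prod_{n=1}^Nk_a(\zeta\pm n).
\]
These functions are holomorphic and invertible for $\pm\zeta\notin\Z_{<0}$. They satisfy $G_a^\pm(\zeta\mp1)=k_aG_a^\pm$ and $g^\pm=G_1^\pm(G_2^\pm)^{-1}$. In vertical strips, $G_a^\pm=(\pm\zeta)^{\mp\hbar\hh_a}(1+O(\zeta^{-1}))$.

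By \eqref{eq:shift}, the functions $(\tilde G_1^+)^{-1}M_{22}(\zeta)G_2^+$ and $\tilde G_2^-M_{11}(\zeta-1)(G_1^-)^{-1}$ are $1$-periodic. Each is holomorphic in a half-plane, hence entire. Since $M_{11}$ and $M_{22}$ commute with $\hh$, Lemma~\ref{lem:asym} shows that both functions tend to $M$. So both are equal to $M$.

The functions
\[
\Pi^+=(\tilde G_1^+)^{-1}M_{21}(\zeta)G_1^+,\qquad\Pi^-=\tilde G_1^-M_{21}(\zeta-1)(G_1^-)^{-1}
\]
are also $1$-periodic, with poles only in $\Z$. By \eqref{eq:poles} and the preceding paragraph,
\[
\Res_0\Pi^+=-M\Res_0\,(G_2^+)^{-1}x^+G_1^+,\qquad\Res_0\Pi^-=\Res_0\,\tilde G_1^-\tilde x^-(\tilde G_2^-)^{-1}\cdot M .
\]
By \eqref{eq:Adk},
\[
(G_1^+)^{-1}x^+G_1^+=\frac{\Gamma(1+\eta)}{\Gamma(1+\eta-\hbar)}\,x^+,\qquad G_2^-x^-(G_2^-)^{-1}=\frac{\Gamma(1-\eta)}{\Gamma(1-\eta-\hbar)}\,x^- .
\]
As $\eta\,x^\pm(\zeta)$ has no pole, we may set $\eta=0$ in the residues. Thus $\Res_0\Pi^+=-c_0ME^\circ$ and $\Res_0\Pi^-=c_0\tilde F^\circ M$, where $c_0=\hbar/(\Gamma(1-\hbar)\Gamma(1+\hbar))$.

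By Lemma~\ref{lem:asym}, $\Pi^\pm$ tends to $0$ as $\epsilon\Im\zeta\to+\infty$. In the opposite direction it grows more slowly than $e^{2\pi|\Im\zeta|}$, so by periodicity it has a limit there. Integrating around a long rectangle of width one shows that this limit is $2\pi\ii\epsilon\Res_0\Pi^\pm$.

Finally, \eqref{eq:shift} gives $\Pi^-=\tilde G\,\Pi^+G^{-1}$, where $G=G_1^+k_1G_1^-$. This function tends to $q^{\epsilon\hh/2}$ as $\epsilon\Im\zeta\to-\infty$. Taking the limit yields the desired identity multiplied by $c_0$, in all degrees. The Yangian of $\algsl_2$ has no $\hbar$-torsion, so we may cancel $c_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rankone}}

Let $V$ be the module and put $\mathsf S=nM_-$, so that $\mathsf S^{-1}=n^{-1}M_+$. The cases $\epsilon=-1$ and $\epsilon=1$ of Proposition~\ref{prop:inter} read
\[
\mathsf SE\mathsf S^{-1}=-Fq^{\hh},\qquad\mathsf SF\mathsf S^{-1}=-q^{-\hh}E .
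\]
The operator $\T$ satisfies the same relations \cite[\S5.2]{Lu}. So $\mathsf N=\T^{-1}\mathsf S$ commutes with $E$, $F$ and $\hh$. Filter $V$ by the action of the elements of positive degree. On the associated graded space, both $\mathsf S$ and $\T$ act as $n$. Hence $\mathsf N$ is unipotent.

We compare squares. We have $\mathsf S^2=(-1)^{\hh}M_+^{-1}M_-$, and $M_+^{-1}M_-$ is the clockwise monodromy of \eqref{eq:ode} around $y=0$. Therefore $\mathsf S^2=(-1)^{\hh}e^{2\pi\ii\hbar\kappa_1}$, where $\kappa_1$ is conjugate to $\kappa$ by an element of $1+(\text{positive degree})$.

On the other hand, $V$ is spanned by the vectors $F^{(r)}\mathbf v$ with $E\mathbf v=0$. If $\mathbf v$ has weight $l$, then $\T F^{(r)}\mathbf v=(-1)^{l-r}q^{(l-r)(r+1)}F^{(l-r)}\mathbf v$. Hence $\T^2=(-1)^{\hh}e^{2\pi\ii\hbar\kappa_2}$, where $\kappa_2$ acts on $F^{(r)}\mathbf v$ by $r(l-r)+l/2$.

The operators $\kappa_1,\kappa_2$ are semisimple, and both induce $\kappa$ on the associated graded space. Moreover $\kappa_2$ commutes with $\mathsf N$. Taking logarithms in $\mathsf S^2=\T^2\mathsf N^2$ gives $\pi\ii\hbar(\kappa_1-\kappa_2)=\log\mathsf N$. So $\kappa_1$ and $\kappa_2$ commute on $\hbar V$. Their difference on $\hbar V$ is then both semisimple and nilpotent, hence zero. Therefore $\mathsf N=1$. \qed

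\section{Proof of Theorem~\ref{thm:main}}

We identify $\widehat\D$ with $\widehat\Y$ by Theorem~\ref{thm:iso} and work in $\A=\Y/\I^N$. All constructions will be compatible with increasing $N$.

\subsection{Part I: varying the elliptic curve}

The assignment $x_{jr}^\pm\mapsto\pm\delta_{j0}x_{0,r+1}^\pm$, $h_{jr}\mapsto0$ respects the defining relations of $\Y$ and so gives a derivation. It raises the degree by one, so it descends to $\A$. We call it $T(d)$.

In the Lie algebra $\A\rtimes\operatorname{Der}\A$, the relations (E) and (C) now hold on all of $\hat\h$. Define $A_h$ for $h\in\hat\h$ by \eqref{eq:A}; the imaginary roots now contribute. The formulas \eqref{eq:equiv} and \eqref{eq:wall} remain valid. Put $z_j=e^{-\alpha_j(\lambda)}$. Then $A_h$ is holomorphic on the polydisc $|z_j|<1$, with value $T(h)$ at the origin.

\begin{Proposition}\label{prop:der}
There is a holomorphic family $\mathcal D(p)$, $|p|<1$, of derivations of $\A$ with the following properties. It vanishes at $p=0$, kills $\hbar$ and $\g[t^{\pm1}]$, and raises the degree by one. Moreover, the connection $\dd-\hat A$ on $\{\Re\delta>0\}\subset\hat\h$, where $\hat A_h=A_h+\delta(h)\mathcal D(e^{-\delta})$, is flat and equivariant.
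\end{Proposition}

\begin{proof}
For $h\in\hat\h'$, let $f(h)=[A_d,A_h]\in\A$. By Proposition~\ref{prop:flat} and (C), we may replace $d$ here by any $d'\in\hat\h$ with $\delta(d')=1$.

The first two paragraphs of the proof of Proposition~\ref{prop:flat} apply to $f(h)$. They show that it has no poles and depends only on $\delta(\lambda)$. Being holomorphic on the polydisc, it is a holomorphic function of $p$. Its value at $p=0$ is $[T(d),T(h)]=0$.

We claim that $f$ is $j$-adjoint for every $j$. Choose $d'$ with $\alpha_j(d')=0$, and evaluate $f$ on the divisor $\alpha_j=0$ using \eqref{eq:wall}:
\[
f(h)=[A_{d'}^0,A_h^0]-\hbar\,\alpha_j(h)\,[A_{d'}^1,\kappa_{\alpha_j}].
\]
The first term is $j$-adjoint, because $A_{d'}^0$ commutes with $\s_j$. The element $A_{d'}^1$ is a linear combination of sums $\sum_{\beta\in S}\beta(h_j)\kappa_\beta$ over strings $S$. By \eqref{eq:string}, it equals $a(h_j)$ for an $\s_j$-equivariant map $a$. If $\Omega_j$ is the Casimir tensor of $\s_j$, then
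\[
[a(h_j),\kappa_{\alpha_j}]=m\bigl((a\otimes1)[h_j\otimes1,\Omega_j]\bigr).
\]
The right side is the value at $h_j$ of an equivariant map. This proves the claim.

Next, the Jacobi identity gives $[f(h),A_{h'}]+[A_h,f(h')]=0$. Its constant Fourier coefficient is $[f(h),T(h')]+[T(h),f(h')]=0$. Hence $T-\varepsilon f$ satisfies (E) and (C) in $\A[\varepsilon]/(\varepsilon^2)$. By Proposition~\ref{prop:pres}, there is a derivation $\mathcal D(p)\colon\Y\to\A$ that kills $\hbar$ and the loop algebra and sends $T(h)$ to $-f(h)$. Since $f(h)$ has degree two, $\mathcal D(p)$ raises the degree by one and descends to $\A$.

By construction, $[\hat A_d,\hat A_h]=f(h)+\mathcal D(T(h))=0$. The form $\hat A$ is closed, so the connection is flat. It is equivariant because $\mathcal D(p)$ kills every $x_j^\pm$.
\end{proof}

The coefficients of $\hat A$ span a finite-dimensional space and have degree one. So they generate a finite-dimensional nilpotent Lie algebra $\mathfrak n\subset\A\rtimes\operatorname{Der}\A$. The connection has logarithmic poles along the divisors $z_j=0$ of the polydisc. It therefore has a unique solution
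\[
\Psi(\lambda)=H(z_0,\dots,z_\ell)\,e^{T(\lambda)}\in\exp\mathfrak n
\]
on the region where all $\Re\alpha_j>0$, with $H$ holomorphic and $H(0)=1$. The group $\exp\mathfrak n$ acts on $\A$ by automorphisms that fix $\hbar$ and $\h$. In the limit over $N$, we obtain an automorphism $\Theta_\lambda=\Ad\Psi(\lambda)$ of $\widehat\Y$. We define
\[
\Xi_\lambda=\Phi\circ\Theta_\lambda\circ\Upsilon .
\]
Its image is dense by Lemma~\ref{lem:Ups}.

\subsection{Part II: reduction to rank one}

For large $N$, a nilpotent module $V$ is a quotient of $\mathcal M=\A\otimes_{U(\g)}V$. The module $\mathcal M$ is finite-dimensional, since each graded piece of $\D$ is a finitely generated right $U(\g)$-module. Both sides of the desired equality are natural in the module, so it suffices to treat $\mathcal M$.

The derivations $T(d)$ and $\mathcal D(p)$ kill $\g$, so they act on $\mathcal M$ through the first factor. Thus $\Psi$ acts on $\mathcal M$, and conjugation by $\Psi(\lambda)$ implements $\Theta_\lambda$.

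Take first $k=0$. By equivariance, the continuation of $\Psi$ along $\gamma_{j,0}$ satisfies $n_j\Psi(s_j\lambda)=\Psi(\lambda)C$ for a constant operator $C$. To compute $C$, choose $\nu\in\hat\h$ with $\alpha_j(\nu)=0$ and $\alpha_i(\nu)=1$ for $i\ne j$. Put $\lambda=\frac y2\alpha_j^\vee+r\nu$ and let $r\to+\infty$.

For $y$ in a compact set avoiding the poles, the equation in $y$ agrees with \eqref{eq:ode} up to $O(e^{-r})$. Here \eqref{eq:ode} is taken for the Yangian of $\s_j$, with parameter $\hbar d_j$. For $\Re y>0$ we have $\Psi(\lambda)e^{-rT(\nu)}=\Psi_+(y)+O(e^{-r})$. This estimate persists when $y$ is continued to $-y$ through the lower strip. The continuation of $\Psi_+$ satisfies
\[
n_j\Psi_+(-y)=\Psi_+(y)\,n_jM_-=\Psi_+(y)\,\Upsilon(\T_{j,0}),
\]
by Theorem~\ref{thm:rankone}. Therefore $e^{r\ad T(\nu)}C=\Upsilon(\T_{j,0})+O(e^{-r})$. The left side is a polynomial in $r$, because $T(\nu)$ is nilpotent. So it is constant, and $C=\Upsilon(\T_{j,0})$.

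For general $k$, choose $\omega_j\in\hat\h$ with $\alpha_i(\omega_j)=\delta_{ij}$. Translation by $2\pi\ii k\omega_j$ preserves the connection and carries $\gamma_{j,0}$ to $\gamma_{j,k}$. It multiplies $\Psi$ on the right by $e^{2\pi\ii kT(\omega_j)}$. So the constant for $\gamma_{j,k}$ is
\[
e^{-2\pi\ii kT(\omega_j)}\,\Upsilon(\T_{j,0})\,e^{2\pi\ii kT(\omega_j)}.
\]
Now $T(\omega_j)$ commutes with $g_j^\pm$, and $[T(\omega_j),x_{jr}^\pm]=\pm x_{j,r+1}^\pm$. By \eqref{eq:Ups}, this conjugation sends $\Upsilon(E_{j,0})$ to $\Upsilon(E_{j,-k})$ and $\Upsilon(F_{j,0})$ to $\Upsilon(F_{j,k})$. Hence the constant is $\Upsilon(\T_{j,k})$.

Along a path with $\delta$ fixed, $\hat A$ coincides with $A$. So $n_j$ composed with the transport of $\dd-A$ along $\gamma_{j,k}$ is
\[
\Psi(\lambda)\,\Upsilon(\T_{j,k})\,\Psi(\lambda)^{-1}=\Xi_\lambda(\T_{j,k}).
\]
It remains to account for the central term in \eqref{eq:nabla}. The function $\mathcal W$ is $\sinh(\alpha_j/2)$ times an $s_j$-invariant function, which does not vanish on $\mathcal C$, on $s_j\mathcal C$ or on their common wall. So the integral of $\dd\log\mathcal W$ along $\gamma_{j,k}$ is $-\pi\ii$. This contributes the factor $e^{\pi\ii Z/h^\vee}$ and completes the proof. \qed

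\end{document}
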